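\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newcommand{\peb}{\operatorname{peb}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\Reach}{\operatorname{Reach}}

\title{Pebble Games and Sparse Graphs in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $(k,\ell)$-pebble game extracts a maximal $(k,\ell)$-sparse subgraph of a multi-graph in quadratic time. For all fixed $k$ and $\ell\in[0,2k)$, and any prescribed order of the edges, we compute its outcome deterministically in $O(m+n^{1+o(1)})$ time. This gives the rank, the components and, after sorting, a maximum weight sparse subgraph. For $k\ge2$ the task is equivalent to bipartite matching, up to polylogarithmic factors. Within the same bound we test generic rigidity and global rigidity in the plane, and recognize sparse graphs in the non-matroidal range $\ell\in[2k,3k)$.
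\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and $m$ edges, where loops and parallel edges are allowed. Fix integers $k\ge1$ and $\ell\in[0,2k)$. We call $G$ \emph{$(k,\ell)$-sparse}, or simply \emph{sparse}, if no set of $n'$ vertices spans more than $\max\{0,kn'-\ell\}$ edges. A sparse graph with $kn-\ell$ edges is \emph{tight}, and a graph with a tight subgraph on all of $V$ is \emph{spanning}. The sparse edge sets are the independent sets of a matroid.

\medskip
\noindent{\bf Historical overview.}
These matroids go back to Lor\'ea \cite{lorea}. For $\ell=k$ the sparse graphs are the unions of $k$ forests, and by Laman's theorem \cite{laman} the $(2,3)$-spanning graphs are the generically rigid graphs in the plane. Jacobs and Hendrickson \cite{jh} introduced the pebble game for the latter case; see also Berg and Jord\'an \cite{bj}. Lee and Streinu \cite{ls} extended it to every $\ell\in[0,2k)$. Their main theorem says that the game recognizes the sparse, tight and spanning graphs, and their version with components runs in quadratic time. De\'ak and Madarasi \cite{dm25} give a quadratic implementation for weighted graphs.

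Faster algorithms are of two kinds. The first kind treats the \emph{lower range} $\ell\le k$, where the matroid is a union of graphic and bicircular matroids. Gabow and Westermann \cite{gw} obtained unweighted bounds of order about $n^{3/2}$ there. For $\ell=k$, almost-linear time was reached by Arkhipov and Kolmogorov \cite{ak}, and with weights by Zhou \cite{zhou}. The second kind only decides whether the \emph{whole} input is sparse. After work on Laman graphs \cite{gw,dk}, De\'ak and Madarasi \cite{dm26} solved this problem in $n^{1+o(1)}$ time for all $\ell<2k$, and also for $\ell=2k$ with $k\le3$. For the rest of the range $[2k,3k)$ with $k\geq 2$ their bounds are $O(n^2)$ or $O(n^2\log n)$.

In the \emph{upper range} $k<\ell<2k$ we know of no earlier subquadratic algorithm that finds the rank or the components of a general graph. This includes the question of whether a graph is rigid in the plane.

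\medskip
\noindent{\bf Our results.}
We remove the quadratic term from all five problems of \cite{ls}, for every $\ell\in[0,2k)$.
\begin{enumerate}\itemsep0pt
\item {\bf Decision:} test whether $G$ is sparse, or tight.
\item {\bf Spanning:} test whether $G$ is spanning.
\item {\bf Extraction:} find a maximal sparse subgraph.
\item {\bf Optimization:} find a sparse subgraph of maximum weight.
\item {\bf Components:} list the components of the extracted subgraph.
\end{enumerate}
Let $M(N)$ bound the time needed to find a maximum matching in a bipartite graph with $N$ edges. We assume that $M(N)/N$ is nondecreasing and that $M(2N)=O(M(N))$. We compute exactly the edges that the pebble game accepts, in time
\begin{equation}\label{eq:time}
O\bigl(m+M(n)\log^2n+n\log^3n\bigr)
\end{equation}
(Theorem~\ref{thm:main}). With the deterministic flow algorithm of van den Brand et al.\ \cite{brand}, $M(N)=N^{1+o(1)}$ and \eqref{eq:time} is $O(m+n^{1+o(1)})$. With Hopcroft and Karp \cite{hk} we get a combinatorial algorithm running in $O(m+n^{3/2}\log^2n)$ time. The matching term is unavoidable: for $k\ge2$, bipartite matching reduces in linear time to computing a final position of the game (Theorem~\ref{thm:lower}). Section~\ref{sec:appl} treats redundancy, global rigidity and the range $\ell\in[2k,3k)$.

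Our outer loop, which solves the $(k,0)$ problem and then prunes the solution, is the one used for $\ell=k$ in \cite{ak,zhou}. Those algorithms contract components. In the upper range components overlap and cannot be contracted, and we show that deleting spanned edges is enough. Centroid decomposition of forests, combined with rooted connectivity, was used for the Decision problem in \cite{dm26}. We apply it twice, which reduces the detection of all components and all minimal blocks to ordinary pebble searches. A new pruning procedure is built on the minimal blocks.

Throughout, $k$ and $\ell$ are constants and the model is the word RAM. Unlike the pebble game, our algorithm needs all the edges in advance. We do not obtain an on-line version.

\section{Properties of Sparse Graphs}\label{sec:prop}

For an edge set $F$, let $V(F)$ be its set of endpoints. Let $F[X]$ be the set of its edges \emph{inside} $X$, that is, with all endpoints in $X$. If $\ell\ge k$ we discard the loops of $G$, which are always rejected. Thus $k|V(e)|>\ell$ for every edge $e$.

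\paragraph{Greedy bases.}
We keep $k$ fixed and vary the second parameter. For $0\le j\le\ell$, we write \emph{$j$-sparse} for $(k,j)$-sparse. A \emph{$j$-circuit} is a minimal edge set that is not $j$-sparse. Such a set $C$ has $|C|>k|V(C)|-j$.

The edges come in a fixed order. For $R\subseteq E$, the \emph{greedy basis} $g_j(R)$ is obtained by scanning $R$ in order and keeping each edge that preserves $j$-sparsity. The pebble game accepts precisely $g_\ell(E)$ \cite[Lemma 14]{ls}. In any matroid, an element is missing from the greedy basis if and only if it is the last element of a circuit. Consequently
\begin{equation}\label{eq:greedy}
g_j(R)\cap R'\subseteq g_j(R')\quad\text{for }R'\subseteq R,
\qquad
g_j(R')=g_j(R)\quad\text{if }g_j(R)\subseteq R'\subseteq R .
\end{equation}

\paragraph{Blocks and components.}
The \emph{slack} of a vertex set is $\sigma_F(X)=k|X|-|F[X]|$. If $F$ is $j$-sparse, then $\sigma_F(X)\ge j$ whenever $k|X|\ge j$. A \emph{$j$-block} of $F$ is a set $X$ with $\sigma_F(X)=j$ and $k|X|>j$. So our blocks always span an edge; we ignore the one-vertex blocks that \cite{ls} allows for $\ell=k$. A maximal block is a \emph{component}. Note that a $j$-sparse set is $(j+1)$-sparse if and only if it has no $j$-block.

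The next lemma collects facts from \cite[Theorem 5, Corollaries 6 and 7]{ls}.

\begin{lemma}[\bf Blocks]\label{lem:blocks}
Let $F$ be $j$-sparse.
\begin{enumerate}\itemsep0pt
\item If $X,Y$ are blocks and $k|X\cap Y|\ge j$, then $X\cup Y$ is a block. If $k|X\cap Y|>j$, so is $X\cap Y$.
\item Components are edge-disjoint, and vertex-disjoint if $j\le k$. A block that shares an edge with a minimal block contains it. In particular, minimal blocks are edge-disjoint.
\item For $e\notin F$, the set $F+e$ fails to be $j$-sparse if and only if $e$ is inside a block. There is then a smallest such block $X_e$, and $F[X_e]+e$ is the unique $j$-circuit in $F+e$.
\end{enumerate}
\end{lemma}

\paragraph{Pebbles.}
A \emph{$k$-orientation} of $F$ is an orientation in which every vertex is the tail of at most $k$ arcs, loops included. By Hall's theorem, one exists if and only if $F$ is $0$-sparse. A vertex that is the tail of $d$ arcs carries $k-d$ \emph{pebbles}. Let $\peb(X)$ count the pebbles on $X$ and let $\out(X)$ count the arcs leaving $X$. Then
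\begin{equation}\label{eq:slack}
\sigma_F(X)=\peb(X)+\out(X).
\end{equation}
Reversing a directed path that ends at a pebble moves that pebble to the start of the path. We write $\Reach(A)$ for the set of vertices reachable from $A$, including $A$. A $k$-orientation restricts to every subgraph, and it lets us list $F[U]$ in $O(|U|)$ time.

\begin{lemma}[\bf Collecting pebbles]\label{lem:collect}
Let $F$ be $j$-sparse and $k$-oriented, and let $A\subseteq U$ with $k|A|\ge j$. In $O(|U|)$ time we can find a $k$-orientation of $F[U]$ with $\peb(A)\ge j$. In it, a set $X$ with $A\subseteq X\subseteq U$ has slack $j$ if and only if $\peb(A)=j$, $\peb(X\setminus A)=0$ and $\out(X)=0$.
\end{lemma}

\begin{proof}
No arc leaves $\Reach(A)$, so this set carries at least $j$ pebbles by \eqref{eq:slack}. While $\peb(A)<j$, reverse a shortest path from $A$ to a pebble outside $A$. At most $j$ searches are needed. The last claim is \eqref{eq:slack}.
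\end{proof}

\section{The Batched $(k,\ell)$-Pebble Game Algorithm}\label{sec:alg}

The algorithm accepts edges in large batches. Each round first solves the easier problem with $\ell=0$, which is a matching problem, on the edges that are still of interest. The answer has at most $kn$ edges and comes with a $k$-orientation. It is then pruned to an $\ell$-sparse set.

\begin{algo}[\bf Batched pebble game]\label{alg:main}\mbox{}\\
{\bf Input:} A graph $G=(V,E)$ with ordered edges.\\
{\bf Output:} The set $g_\ell(E)$, a $k$-orientation of it, and its components.\\
{\bf Method:} Start with $T=\emptyset$ and repeat the following round.
\begin{enumerate}\itemsep0pt
\item Let $R$ consist of $T$ and all edges that are not inside a component of $T$.
\item {\bf Relax.} Compute $P=g_0(R)$ and a $k$-orientation of $P$.
\item {\bf Prune.} Compute $T'=g_\ell(P)$, with the inherited orientation.
\item Compute the components of $T'$. If $T'=T$, stop and return $T'$. Otherwise set $T=T'$.
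\end{enumerate}
\end{algo}

\noindent{\bf Complexity analysis.}
We show in Section~\ref{sec:correct} that there are $O(\log n)$ rounds and that $R$ only shrinks. Steps 3 and 4 take $O(n\log^2n)$ time each (Lemmas~\ref{lem:prune} and~\ref{lem:detect}). The set $R$ is never written down: membership in it is tested in constant time (Lemma~\ref{lem:query}). Step 2 takes $O(M(n)\log n)$ time, plus constant time for each edge that it discards permanently (Lemmas~\ref{lem:thin} and~\ref{lem:match}). The total is \eqref{eq:time}.

\section{The Batched Game agrees with the Pebble Game}\label{sec:correct}

\begin{theorem}[\bf Pebble games in almost-linear time]\label{thm:main}
Fix $k\ge1$ and $\ell\in[0,2k)$. For any graph and any order of its edges, Algorithm~\ref{alg:main} computes the set of edges accepted by the $(k,\ell)$-pebble game, a $k$-orientation of this set, and its components. It is deterministic and runs in time
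\[
O(m+M(n)\log^2n+n\log^3n),\quad\text{which is }O(m+n^{1+o(1)}).
\]
\end{theorem}

\begin{corollary}\label{cor:five}
The Decision, Spanning, Extraction and Components problems can be solved in $O(m+n^{1+o(1)})$ time. The same holds for Optimization, after the weights are sorted.
\end{corollary}

Indeed, $G$ is sparse if every edge is accepted, and spanning if $kn-\ell$ edges are accepted. For Optimization, order the edges of positive weight from heaviest to lightest.

Two lemmas give correctness and the number of rounds. The first says that pruning never keeps a wrong edge. For $\ell=k$ it is Zhou's two-stage greedy lemma \cite{zhou}.

\begin{lemma}\label{lem:twostage}
If $P=g_0(R)$, then $g_\ell(P)\subseteq g_\ell(R)$.
\end{lemma}

\begin{proof}
Let $e\in P\setminus g_\ell(R)$. Then $e$ is the last edge of an $\ell$-circuit $C\subseteq R$. It suffices to show that $C\subseteq P$, since then $e\notin g_\ell(P)$.

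Let $P'$ be the part of $P$ preceding $e$, and let $Z$ be the union of the $0$-blocks of $P'$. By Lemma~\ref{lem:blocks}, $|P'[Z]|=k|Z|$, and every edge of $R\setminus P$ preceding $e$ is inside $Z$. Since $P$ is $0$-sparse, $e$ is not inside $Z$.

Suppose that $C\not\subseteq P$, and put $X=V(C)$. Then $C[Z]$ is a nonempty proper subset of $C$, so $|C[Z]|\le k|X\cap Z|-\ell$. The other edges of $C$ lie in $P[X\cup Z]\setminus P[Z]$, a set of size at most $k|X\cup Z|-k|Z|=k|X\setminus Z|$. Hence $|C|\le k|X|-\ell$, which is impossible for a circuit.
\end{proof}

\begin{lemma}[\bf Invariants of the batched game]\label{lem:inv}
Let $B=g_\ell(E)$. Each set $R$ is contained in the previous one, and in every round
\[
T\subseteq T'\subseteq B\subseteq R
\qquad\text{and}\qquad
|B\setminus T'|\le\frac{\ell}{\ell+1}\,|B\setminus T| .
\]
\end{lemma}

\begin{proof}
We use induction on the round, so $T\subseteq B$. As $B$ is sparse, no edge of $B\setminus T$ is inside a block of $T$. Thus $B\subseteq R$ and $g_\ell(R)=B$. Lemma~\ref{lem:twostage} gives $T'\subseteq B$.

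Next we show $T\subseteq T'$. This is trivial in the first round. Otherwise, let $T^-$ and $R^-$ be the sets of the previous round. We have $T^-\subseteq T\subseteq g_0(R^-)$, and every block of $T^-$ is a block of $T$. Therefore $T\subseteq R\subseteq R^-$. By \eqref{eq:greedy}, first $T\subseteq g_0(R)=P$, and then $T\subseteq B\cap P\subseteq g_\ell(P)=T'$.

Now let $e\in P\setminus T'$. It is inside a component $K$ of $T'$. This component spans an edge of $T'\setminus T$, for otherwise $K$ would be a block of $T$ and $e$ would not be in $R$. Components are edge-disjoint, so at most $|T'\setminus T|$ of them arise in this way. Each spans $k|K|-\ell$ edges of $T'$ and at most $k|K|$ edges of $P$. Hence $|P\setminus T'|\le\ell\,|T'\setminus T|$. Finally $|B|\le|P|$, because $B$ is a $0$-sparse subset of $R$. So
\[
|B\setminus T'|\le|P\setminus T'|\le\ell\,\bigl(|B\setminus T|-|B\setminus T'|\bigr).\qedhere
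\]
\end{proof}

If $T'=T$, the inequality forces $T=B$. Since $|B|\le kn$, this happens within $O(\log n)$ rounds. The next two sections supply the subroutines and so complete the proof of Theorem~\ref{thm:main}.

\section{Component Detection and Pruning}\label{sec:anchor}

A pebble search detects the blocks through a given edge in linear time. Repeating it at every edge is what makes the pebble game quadratic. We show that searches of near-linear total size suffice.

\paragraph{Anchors.}
An \emph{anchored set} is a pair $(U,A)$ with $A\subseteq U\subseteq V$. It \emph{captures} $X$ if $A\subseteq X\subseteq U$, and its \emph{size} is $|U|$. We use the following theorem, stated here with all arcs reversed.

\begin{theorem}[Gabow \cite{gabow}]\label{thm:gabow}
Let $D$ be a directed multi-graph with $n$ vertices, $m$ arcs and a root $r$, in which at least $t$ arcs leave every nonempty vertex set avoiding $r$. In $O(tm\log n)$ time one can find $t$ arc-disjoint spanning trees of the underlying undirected graph such that every vertex other than $r$ is the tail of exactly $t$ arcs of their union.
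\end{theorem}

\begin{lemma}\label{lem:one}
Let $1\le t\le k$, and let $F$ be $t$-sparse and $k$-oriented on $n$ vertices. In $O(n\log n)$ time we can list anchored sets $(U,\{c\})$, of total size $O(n\log n)$, such that every nonempty $X$ with $\sigma_F(X)<2t$ is captured by one of them.
\end{lemma}

\begin{proof}
Delete the loops, add a root $r$, and replace each pebble by an arc from its vertex to $r$. By \eqref{eq:slack}, exactly $\sigma_F(X)\ge t$ arcs leave each nonempty $X\subseteq V$. Take the trees of Theorem~\ref{thm:gabow} and delete $r$, obtaining $t$ forests on $V$. The trees have $t|X|$ arcs with tail in $X$. If $X$ induces a disconnected subgraph in every forest, then at most $t(|X|-2)$ of these arcs are inside $X$, and so $\sigma_F(X)\ge2t$. Thus every set that we must capture is connected in one of the forests.

For each tree of each forest, with vertex set $U$, choose a centroid $c$: a vertex whose removal leaves trees with at most $|U|/2$ vertices. List $(U,\{c\})$, remove $c$, and recurse. A connected set stays within a single tree until one of its vertices is chosen, and at that moment it is captured. The recursion has depth $O(\log n)$.
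\end{proof}

\begin{lemma}[\bf Anchored cover]\label{lem:cover}
Let $F$ be $j$-sparse and $k$-oriented on $n$ vertices. In $O(n\log^2n)$ time we can list anchored sets $(U,A)$ with $|A|=\lceil j/k\rceil$, of total size $O(n\log^2n)$, such that every $j$-block is captured by one of them.
\end{lemma}

\begin{proof}
For $j=0$ take $(V,\emptyset)$. For $1\le j\le k$ use Lemma~\ref{lem:one} with $t=j$.

Let $k<j<2k$, so $F$ has no loops. Lemma~\ref{lem:one} with $t=k$ gives pairs $(U,\{c\})$ capturing all $j$-blocks. For each pair, collect $k$ pebbles on $c$ in $F[U]$, so that all edges at $c$ point to $c$. Replace each arc $vc$ by a loop at $v$. This gives a $k$-oriented graph $F_c$ on $U-c$, and for nonempty $Y\subseteq U-c$,
\[
\sigma_{F_c}(Y)=\sigma_F(Y+c)-k\ge j-k .
\]
So $F_c$ is $(j-k)$-sparse. If $X$ is a $j$-block captured by $(U,\{c\})$, then $X-c$ is nonempty and has slack $j-k$ in $F_c$. Apply Lemma~\ref{lem:one} to $F_c$ with $t=j-k$, and for each resulting pair $(U',\{c'\})$ list $(U'+c,\{c,c'\})$. The time and size spent on $(U,\{c\})$ are $O(|U|\log n)$.
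\end{proof}

\paragraph{Detecting blocks.}
Inside an anchored set, blocks are described by reachability.

\begin{lemma}\label{lem:detect}
Let $F$ be $j$-sparse and $k$-oriented on $n$ vertices. All its components and all its minimal $j$-blocks can be listed in $O(n\log^2n)$ time.
\end{lemma}

\begin{proof}
For each pair $(U,A)$ of Lemma~\ref{lem:cover}, orient $F[U]$ as in Lemma~\ref{lem:collect}. If $\peb(A)>j$, the pair captures no block and we skip it. Otherwise we produce \emph{candidates} in $O(|U|)$ time, as follows.

For components, let $X^*$ be the set of vertices of $U$ that cannot reach a pebble outside $A$. By Lemma~\ref{lem:collect}, $X^*$ contains every captured block, and it is itself a block if it contains $A$ and spans an edge. In that case it is a candidate. Every component is therefore a candidate. By Lemma~\ref{lem:blocks}, the component spanning a given edge is a largest candidate spanning that edge. One pass through the edges of the candidates finds them all.

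For minimal blocks there are two cases.
\begin{itemize}\itemsep0pt
\item If $k|A|>j$, the only candidate is $\Reach(A)$, provided it has no pebble outside $A$. It is then a block, and it is contained in every captured block.
\item If $k|A|=j$, no arc has its tail in $A$. The candidates are the sets $A\cup Z$, where $Z$ is a strong component of the digraph on $U\setminus A$ that has no pebble and sends arcs only into $A\cup Z$. These are blocks. Every captured block $X$ contains one, since we may take for $Z$ a sink strong component of the digraph on $X\setminus A$.
\end{itemize}
So all candidates are blocks, and all minimal blocks are candidates. By Lemma~\ref{lem:blocks}(2), a candidate is minimal if and only if none of its edges is inside a smaller candidate. We test this by recording, for each edge, the least size of a candidate spanning it. Repeated minimal blocks are recognized by a shared edge.
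\end{proof}

\begin{lemma}[\bf Component queries]\label{lem:query}
Given a $k$-oriented $\ell$-sparse set $F$ and its components, after $O(n)$ preprocessing we can test in constant time whether any given edge is inside a component.
\end{lemma}

\begin{proof}
For $\ell\le k$, label each vertex by its component. Let $\ell>k$. Call $v\in K$ a \emph{port} of the component $K$ if it carries a pebble or is the tail of an arc leaving $K$. By \eqref{eq:slack}, $K$ has at most $\ell$ ports. If $v\in K$ is not a port, its $k$ outgoing arcs are inside $K$. So there is at most one such $K$ for each $v$, and we call it the \emph{home} of $v$. Let $H$ be the graph joining every two ports of a common component. Two vertices share a component if and only if they have the same home, or one is a port of the other's home, or they are adjacent in $H$. The first two conditions take constant time to check.

For the third, let $K_1,\dots,K_s$ be the components with at least two vertices in a set $X$. Counting the edges of $F$ inside $X\cup K_1\cup\dots\cup K_s$ gives
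\[
\sum_i(k|K_i|-\ell)\le k|X|+k\sum_i|K_i\setminus X|,
\qquad\text{so}\qquad
s\le\sum_i(k|K_i\cap X|-\ell)\le k|X| .
\]
Hence every $X$ spans at most $\binom{\ell}{2}k|X|$ edges of $H$. Repeatedly removing a vertex of least degree orders $V$, in linear time, so that each vertex has $O(1)$ later neighbors in $H$. We store these neighbors.
\end{proof}

\paragraph{Pruning.}
We raise the sparsity of $P$ one unit at a time. It would be wrong to delete the last edge of each minimal $j$-block, since that edge may belong to $g_\ell(P)$. We therefore descend inside each minimal block until we reach an $\ell$-circuit.

\begin{algo}[\bf Pruning]\label{alg:prune}\mbox{}\\
{\bf Input:} An ordered, $k$-oriented edge set $P$.\\
{\bf Output:} $g_\ell(P)$.\\
{\bf Method:} Set $F=P$. For $j=0,\dots,\ell-1$, list the minimal $j$-blocks of $F$, and for each such block $X$ do the following.
\begin{enumerate}\itemsep0pt
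\item Set $C_j=F[X]$.
\item For $i=j+1,\dots,\ell-1$: remove any one edge from $C_{i-1}$, find a minimal $i$-block of the remaining edge set, and let $C_i$ be its set of edges.
\item Delete from $F$ the last edge of $C_{\ell-1}$.
\end{enumerate}
Return $F$.
\end{algo}

\begin{lemma}\label{lem:prune}
Algorithm~\ref{alg:prune} returns $g_\ell(P)$ in $O(n\log^2n)$ time.
\end{lemma}

\begin{proof}
Assume that $F$ is $j$-sparse when stage $j$ begins; this holds for $j=0$. We claim that each $C_i$ is $i$-sparse and has $V(C_i)$ as its only $i$-block. This is clear for $i=j$. Given the claim for $i-1$, removing an edge from $C_{i-1}$ destroys its only $(i-1)$-block. The remainder is thus $i$-sparse. It has $k|V(C_{i-1})|-i$ edges, a positive number because $k|V(e)|>\ell$ for every edge. So it has an $i$-block, and the claim follows for $i$.

For $i=\ell-1$ the claim says that $C_{\ell-1}$ is an $\ell$-circuit. Its last edge is not in $g_\ell(P)$, so $g_\ell(P)\subseteq F$ throughout. Every $j$-block of $F$ contains a minimal one and hence loses an edge during stage $j$. Deleting edges only increases slack, so no new $j$-block appears. Thus $F$ is $(j+1)$-sparse after stage $j$. At the end $F$ is $\ell$-sparse, and $F=g_\ell(F)=g_\ell(P)$ by \eqref{eq:greedy}.

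For fixed $i$ and $j$, the sets $C_i$ arising from different blocks are edge-disjoint, so they have $O(n)$ vertices in total. Lemma~\ref{lem:detect} handles them all in $O(n\log^2n)$ time, and there are $O(\ell^2)$ pairs $(i,j)$.
\end{proof}

\section{Pebble Games and Bipartite Matching}\label{sec:match}

\paragraph{The relaxation step.}
We first cut $R$ down to $O(n)$ edges without reading all of it. At the start of Algorithm~\ref{alg:main} we build, in $O(m)$ time, the ordered list of edges at each vertex. An entry that is no longer in $R$ is \emph{stale}. Since $R$ only shrinks, stale entries can be unlinked permanently.

\begin{lemma}\label{lem:thin}
Given these lists and a constant-time membership test for $R$, we can find a set $W$ with $g_0(R)\subseteq W\subseteq R$ and $|W|\le2kn$. The time is $O(n\log n)$, plus $O(1)$ for each stale entry unlinked.
\end{lemma}

\begin{proof}
Number the edges in order. Start with $U=V$, $\tau=m$ and $W=\emptyset$. Call an edge of $R$ \emph{active} if it is inside $U$ and its number is at most $\tau$. Repeat the following until $U$ is empty.
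\begin{enumerate}\itemsep0pt
\item[(a)] If some $v\in U$ meets fewer than $2k$ active edges, add them to $W$ and remove $v$ from $U$.
\item[(b)] Otherwise, let $\theta$ be the maximum over $v\in U$ of the number of the $2k$-th active edge at $v$. Add edge $\theta$ to $W$ and set $\tau=\theta-1$.
\end{enumerate}
In case (b), every $X\subseteq U$ meets at least $k|X|$ active edges numbered at most $\theta$. By Hall's theorem we can assign $k$ of these to each vertex of $U$, with no edge used twice. They form a $0$-sparse set in which $U$ is a block. So the active edges numbered above $\theta$ are not in $g_0(R)$. Every other edge that ceases to be active enters $W$, and thus $g_0(R)\subseteq W$. Each step (b) is followed by a step (a), which gives $|W|\le2kn$.

To implement this, each $v\in U$ keeps a \emph{window} of its first $2k$ active edges, or all of them if there are fewer. A heap on the windows selects the next step. An edge leaves a window only when it enters $W$. We refill a window by advancing a pointer along the list of $v$, never passing a number above $\tau$. Each entry that is skipped is either stale, and we unlink it, or has an endpoint outside $U$. In the second case it was active when that endpoint was removed, so it is in $W$. Apart from the unlinking, there are $O(n+|W|)$ list and heap operations.
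\end{proof}

By \eqref{eq:greedy}, $g_0(R)=g_0(W)$. We compute it by the divide-and-conquer method that Spencer and Mayr \cite{sm} used for vertex-weighted matchings.

\begin{lemma}\label{lem:match}
For an ordered set $W$ of $O(n)$ edges, $g_0(W)$ and a $k$-orientation of it can be found in $O(M(n)\log n)$ time.
\end{lemma}

\begin{proof}
A largest $0$-sparse subset, together with a $k$-orientation, is given by a maximum matching between the edges and $k$ copies of each vertex. We solve instances $(S,Q)$, in which $S$ is $0$-sparse and precedes $Q$, and $g_0(S\cup Q)$ is required. The first instance is $(\emptyset,W)$. If $|Q|\le1$, one matching suffices.

Otherwise split $Q$ into an earlier half $Q_1$ and a later half $Q_2$. Find a largest $0$-sparse set $I\subseteq S\cup Q_1$ with a $k$-orientation. Let $Z$ be the set of vertices that cannot reach a pebble, so that $|I[Z]|=k|Z|$. Let $S'$ consist of the edges of $S\cup Q_1$ not inside $Z$. Then $S'\subseteq I$, since otherwise we could bring a pebble to an endpoint of a missing edge and enlarge $I$. So $S\cup Q_1$ has rank $k|Z|+|S'|$, and deleting any edge of $S'$ lowers the rank. Hence $g_0(S\cup Q_1)=S'\cup J$, where $J$ solves the instance $(S[Z],Q_1[Z])$ and $|J|=k|Z|$.

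The edges of $Q_2[Z]$ are rejected. For a set $F$ with no edge inside $Z$, let $F/Z$ be obtained by turning each edge with one endpoint in $Z$ into a loop at its other endpoint. Since $J$ uses all the pebbles of $Z$, the set $J\cup F$ has a $k$-orientation if and only if $F/Z$ has one. So the remaining decisions are given by the instance $\bigl(S'/Z,\,(Q_2\setminus Q_2[Z])/Z\bigr)$.

The two new instances are edge-disjoint, and we drop their isolated vertices. Each of the $O(\log n)$ levels of the recursion therefore costs $O(M(n))$. One more matching orients the result.
\end{proof}

\paragraph{The converse reduction.}
The proof of Theorem~\ref{thm:main} is now complete. We show next that, up to logarithmic factors, its bound can be improved only by improving bipartite matching.

\begin{theorem}[\bf Matching reduces to the pebble game]\label{thm:lower}
Fix $k\ge2$ and $\ell\in[0,2k)$. Let $H_0$ be a simple bipartite graph with $N$ edges, sides $L_0$ and $R_0$, and no isolated vertex. In $O(N)$ time we can construct an ordered graph $G$, with $O(N)$ vertices and edges, such that:
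\begin{enumerate}\itemsep0pt
\item $G$ is sparse if and only if some matching of $H_0$ covers $L_0$;
\item the number of accepted edges of $G$ determines the matching number $\nu(H_0)$;
\item any $k$-orientation of the accepted edges yields a maximum matching of $H_0$ in $O(N)$ time.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Bounded degree.} We begin with the standard splitting of vertices. Replace each vertex $x$, of degree $d_x$, by a path on $2d_x-1$ vertices, and attach its old edges one each to the odd-numbered vertices of the path. The resulting bipartite graph $H$ has maximum degree at most $3$. Put $\Delta=\sum_x(d_x-1)$. A matching of $H_0$ extends to a matching of $H$ with $\Delta$ more edges. Conversely, a matching of $H$ with $t_x$ old edges at the path of $x$ uses at most $d_x-\max\{1,t_x\}$ edges of that path. Dropping the path edges, and all but at most one old edge at each path, gives a matching of $H_0$ and loses at most $\Delta$ edges. So $\nu(H)=\nu(H_0)+\Delta$. The side $L$ of $H$ that contains the odd vertices of the paths of $L_0$ has $|L|=|L_0|+\Delta$.

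\emph{Orientations.} Put $c(x)=\deg_H(x)-1$ for $x\in L$ and $c(y)=1$ for $y\notin L$; thus $c\le2\le k$. Call $F\subseteq E(H)$ \emph{feasible} if it has an orientation with out-degrees bounded by $c$. By Hall's theorem, this means that $|F[X]|\le c(X)$ for all $X$, where $c(X)=\sum_{v\in X}c(v)$. Given a matching, direct its edges into $L$, and direct $c(x)$ other edges out of each $x\in L$. This gives a feasible set with $c(L)$ more edges than the matching. Conversely, in an oriented feasible set $F$, at least $|F|-c(L)$ vertices of $L$ have an entering arc. Choosing one such arc for each gives a matching. So the largest feasible sets have $c(L)+\nu(H)$ edges, and $|E(H)|=c(L)+|L|$.

\emph{The graph $G$.} Let $\Gamma$ be a tight graph on $k|V(H)|$ new vertices. To build it, take a tight graph on $2k$ vertices \cite[Theorem 2]{ls} and repeatedly join a new vertex to $k$ distinct old ones. Join each $v\in V(H)$ to $k-c(v)$ vertices of $\Gamma$, using each vertex of $\Gamma$ at most once. Let $E_0$ consist of these links and the edges of $\Gamma$. The graph $G$ has the edges $E_0$ followed by $E(H)$.

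We claim that $E_0\cup F$ is sparse if and only if $F$ is feasible. The count on $X\cup V(\Gamma)$, for $X\subseteq V(H)$, is exactly the inequality $|F[X]|\le c(X)$. This proves necessity. Now let $F$ be feasible, $X\subseteq V(H)$ and $Y\subseteq V(\Gamma)$. If $k|Y|\ge\ell$, then $X\cup Y$ spans at most
\[
(k|Y|-\ell)+(k|X|-c(X))+c(X)=k|X\cup Y|-\ell
\]
edges. Otherwise $|Y|\le1$ and $Y$ spans no edge, so $X\cup Y$ induces a subgraph of $H$ with at most one pendant edge added. Any $p\ge2$ vertices of $H$ span at most $\min\{\lfloor p^2/4\rfloor,3p/2\}\le2p-3$ edges, and a pendant edge preserves the bound $2p-3$. As $2p-3\le kp-\ell$, the claim follows.

The accepted set is therefore $E_0\cup F$ with $F$ a largest feasible set, which gives (1) and (2). For (3), collect $\ell$ pebbles on $V(\Gamma)$ by Lemma~\ref{lem:collect}. No arc then leaves $V(\Gamma)$, so all links point into $\Gamma$, and $F$ is oriented with out-degrees bounded by $c$. The two conversions above give a maximum matching of $H_0$.
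\end{proof}

Thus, for each $k\ge2$ and $\ell\in[0,2k)$, the output of Theorem~\ref{thm:main} can be computed in time linear up to a polylogarithmic factor if and only if a maximum bipartite matching can.

\section{Applications}\label{sec:appl}

\noindent{\bf Redundancy and rigidity.}
A \emph{bridge} is an edge that lies in no $\ell$-circuit. A spanning graph is \emph{redundant} if it remains spanning after the deletion of any one edge, that is, if it has no bridge. The bound given in \cite{ls} for finding the bridges is $O(mn)$.

\begin{theorem}[\bf Bridges]\label{thm:bridges}
For $\ell\in[0,2k)$, all bridges can be found in $O(m+M(n)\log^2n+n\log^4n)$ time.
\end{theorem}

\begin{proof}
Compute $B=g_\ell(E)$ and $B'=g_\ell(E\setminus B)$, with $k$-orientations. No edge outside $B$ is a bridge. For $e\in B'$, let $X_e$ be the smallest block of $B$ with $e$ inside it. An edge $b\in B$ that is inside some $X_e$ lies in a circuit. If $b$ is inside no $X_e$, then $B-b$ spans $B'$ in the matroid, hence spans $E-b$, and $b$ is a bridge. So it suffices to mark $\bigcup_{e\in B'}B[X_e]$.

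Take the anchored cover of $B$. For each pair $(U,A)$, apply Lemmas~\ref{lem:detect} and~\ref{lem:query} to $B[U]$ and to $B[U-a]$ for $a\in A$. An edge $e\in B'[U]$ is inside a component of $B[U']$ if and only if $X_e\subseteq U'$. So these queries identify the set $Q$ of edges $e\in B'$ for which $(U,A)$ captures $X_e$.

If $Q\neq\emptyset$, orient $B[U]$ as in Lemma~\ref{lem:collect}. For $e\in Q$, the set $\Reach(A\cup V(e))$ is contained in $X_e$ and is a block, so it equals $X_e$. Hence $\bigcup_{e\in Q}B[X_e]$ consists of the arcs with tail in $\Reach(A\cup V(Q))$, and one search marks them. Each pair costs $O(|U|\log^2n)$, and every $X_e$ is captured by some pair.
\end{proof}

\begin{corollary}
Generic rigidity, redundant rigidity and generic global rigidity of a simple graph in the plane can be decided, and its rigid components listed, deterministically in $O(m+n^{1+o(1)})$ time.
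\end{corollary}

\begin{proof}
Take $(k,\ell)=(2,3)$. By Laman's theorem, the rigid graphs are the spanning ones, and the rigid components are the components of a maximal sparse subgraph. A graph on at least four vertices is generically globally rigid in the plane if and only if it is $3$-connected and redundantly rigid \cite{jj}. Finally, $3$-connectivity can be tested in linear time \cite{ht}.
\end{proof}

\noindent{\bf Beyond the matroidal range.}
For $\ell\in[2k,3k)$ the usual convention is that $G$ is simple and that $\sigma_E(X)\ge\ell$ is required only when $|X|\ge3$. The case $(3,6)$ is Maxwell's count in three dimensions. There is no matroid in general, so we consider only the Decision problem. Here the constants in our time bound are exponential in $k\log k$.

\begin{theorem}[\bf The extended range]\label{thm:ext}
For fixed $k$ and $\ell\in[2k,3k)$, we can decide whether a simple graph is $(k,\ell)$-sparse, deterministically, in $O(m+M(n)+n\log n)$ time.
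\end{theorem}

We use a simple fact about a forest on $N$ vertices. For any $s>0$, we can find in linear time an \emph{$s$-net}: a set of at most $N/s$ vertices that meets every connected subgraph with at least $s$ vertices. To do so, work upwards from the leaves, and whenever the remaining subtree of a vertex has at least $s$ vertices, select that vertex and cut off the subtree.

The following lemma is a pebble version of the local cut search of Chechik et al.\ \cite{chechik}.

\begin{lemma}\label{lem:local}
Let $E$ be $k$-oriented and let $\ell\in[2k,3k)$. Given a set $A$ of three vertices and an integer $s\ge1$, a search taking $O(s)$ time either fails or returns a set $Y\supseteq A$ with $\sigma_E(Y)<\ell$. It does not fail if some $X\supseteq A$ has $|X|<2s$ and $\sigma_E(X)<\ell$.
\end{lemma}

\begin{proof}
The search may add extra pebbles. Put $\varphi(Y)=\peb(Y)+\out(Y)$, counting these too. Then $\varphi\ge\sigma_E$, and moving a pebble changes no value of $\varphi$.

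A recursive call fails if $\peb(A)\ge\ell$. Otherwise it grows a search forest from $A$ along the arcs, until one of the following happens.
\begin{enumerate}\itemsep0pt
\item[(a)] A pebble is found outside $A$. Move it to $A$ and recurse.
\item[(b)] The search is exhausted. Return $Y=\Reach(A)$, for which $\varphi(Y)=\peb(A)<\ell$.
\item[(c)] The forest has $(\ell+2)s$ vertices. Take an $s$-net of it. For each $w\notin A$ in the net in turn, add a pebble on $w$, move it to $A$, and recurse.
\end{enumerate}
All changes are undone on returning from a call. Each level of recursion increases $\peb(A)$, so the depth is at most $\ell$. The branching is at most $\ell+2$, and out-degrees stay at most $k+\ell$. Hence the time is $O(s)$.

Suppose $X$ exists. We follow a branch along which $\varphi(X)<\ell$; such a branch cannot fail, since $\peb(A)\le\varphi(X)$. Only case (c) needs attention. Removing $X$ from the forest leaves more than $\ell s$ vertices. They form fewer than $\ell$ trees, because each tree is entered by an arc leaving $X$. So the net contains some $w\notin X$, and a pebble added there does not change $\varphi(X)$.
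\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
If $\ell=3k-1$, then $G$ is sparse if and only if its edges form a matching. So let $\ell\le3k-2$, which implies $k\ge2$. If $m>kn$, or if one matching computation shows that there is no $k$-orientation, then $G$ is not sparse. Otherwise fix a $k$-orientation $D$.

Suppose that $G$ is not sparse, and let $X$ be minimal with $|X|\ge3$ and $\sigma_E(X)<\ell$. For $v\in X$, let $X_v$ be the set reachable from $v$ by paths within $X$. By \eqref{eq:slack}, $\sigma_E(X_v)\le\sigma_E(X)$. So either $X_v=X$, and we call $v$ \emph{good}, or $|X_v|\le2$, and we call $v$ \emph{bad}. A bad vertex is the tail of at most one arc inside $X$, so it contributes at least $k-1$ to $\peb(X)+\out(X)\le3k-3$. Thus there are at most three bad vertices. Some vertex is good: otherwise $|X|=3$ and $X$ spans a triangle, but an oriented triangle has a vertex that reaches the other two. A path within $X$ that ends at a good vertex uses only good vertices, so the good vertices induce a strongly connected digraph.

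For each power of two $s\le n$, we construct sets $\emptyset=S_0\subseteq S_1\subseteq\dots\subseteq S_4$. Given $S_{i-1}$, choose one root in each sink strong component of $D-S_{i-1}$, and take a spanning forest of $D-S_{i-1}$ directed towards these roots. Obtain $S_i$ by adding to $S_{i-1}$ an $\frac{s}{4(\ell+3)}$-net of this forest. This takes $O(n)$ time, and $|S_4|=O(n/s)$.

We claim that $S_4$ contains a good vertex when $s\le|X|<2s$. Suppose that $S_{i-1}$ contains none. Then $X\setminus S_{i-1}$ has at least $\max\{1,|X|-3\}\ge s/4$ vertices. Consider the trees that the forest induces on it. The top vertex of each is bad, or is a good root, or is the tail of an arc leaving $X$. There is at most one good root, since the good vertices lie in one strong component of $D-S_{i-1}$. So there are at most $3+1+(\ell-1)=\ell+3$ trees. One of them meets the net, and $S_i$ gains a new vertex of $X$. As at most three vertices are bad, the claim follows.

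For each $v\in S_4$, there are $O(1)$ triples $A\ni v$ whose vertices are all reachable from $v$ within $A$. Run Lemma~\ref{lem:local} on each of them. Any set returned shows that $G$ is not sparse. If $v$ is good, one of its triples lies in $X$, so a set is returned when $s\le|X|<2s$. Each of the $O(\log n)$ values of $s$ costs $O(n)$ time.
\end{proof}

\end{document}
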